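\documentclass[]{article}
\usepackage{amsmath,amsfonts,amssymb}
\title{Growth rates of quotients of free groups\\ and of small cancellation groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{notation}{Notation}
\newtheorem{proposition}{Proposition}
\newtheorem{rem}{Remark}

\begin{document}
\maketitle

\begin{abstract}
We prove that every number in $[1,2k-1]$ is the exponential growth rate of a group with $k$ generators. More generally, the growth rates of the quotients of a cubulated hyperbolic group fill the whole interval between $1$ and the growth rate of the group.
\end{abstract}

\section{Introduction}

Throughout the paper a group $G$ comes with a finite generating set, and its quotients come with the image of this set. We write $B_G(n)$ for the set of elements of word length at most $n$. The growth rate of $G$ is
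$$
v(G)=\lim_{n\to\infty}\sqrt[n]{\#B_G(n)}.
$$
For the free group $F_k$, generated by a basis, $v(F_k)=2k-1$. Hence the set
$$
\Omega_k=\{v(F_k/N)\mid N\lhd F_k\}
$$
of growth rates of $k$-generated groups is contained in $[1,2k-1]$. Put $\Omega=\bigcup_k\Omega_k$.

It follows from the work of Grigorchuk and de la Harpe \cite{GH} that $\Omega$ is dense in $[1,\infty)$. Answering a question of de la Harpe, Erschler \cite{Er} proved that $\#\Omega_2=2^{\aleph_0}$. Her examples are small cancellation groups with very sparse sets of relators. It is also known that the growth rate of a non-elementary torsion-free hyperbolic group is a limit of growth rates of its proper quotients (see \cite{Sh} for free groups and \cite{Ol}, \cite{Co} in general). As far as we know, it has remained open whether $\Omega$ contains an interval, and whether $\Omega_2$ is dense in $[1,3]$.

Several parallel problems have been studied. Kassabov and Pak \cite{KP2} found a continuum of values for the spectral radius, the asymptotic entropy and the percolation thresholds. Tamuz and Zheng \cite{TZ} showed that the set of asymptotic entropies of quotients of $F_k$ has no isolated points, except possibly its maximum. Louvaris, Wise and Yehuda \cite{LWY} realized every number in $[1,2k-1]$ as the growth rate of a {\it subgroup} of $F_k$ (see also \cite{CLWY}). There the growth is measured in the metric of the ambient group, so their theorem gives no information about $\Omega_k$.

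Our main result determines $\Omega_k$. By a $p$-group we mean a group, possibly infinite, in which the order of each element is a power of $p$.

\begin{theorem}\label{main}
For every $k\ge 2$
$$
\Omega_k=[1,2k-1].
$$
In particular, $\Omega_2=[1,3]$ and $\Omega=[1,\infty)$. Moreover:
\begin{enumerate}
\item There are normal subgroups $N_t$ of $F_k$, $1\le t<2k-1$, decreasing in $t$, such that $F_k/N_t$ is a residually finite amenable $2$-group and $v(F_k/N_t)=t$.
\item Every $t\in(1,2k-1)$ is the growth rate of $2^{\aleph_0}$ pairwise non-isomorphic $k$-generated groups.
\end{enumerate}
\end{theorem}

As a corollary, the growth rates of finitely presented $k$-generated groups are dense in $[1,2k-1]$.

The free group can be replaced by many other hyperbolic groups, and one can also prescribe a quotient of the group that is constructed.

\begin{theorem}\label{hyp}
Let $G$ be a hyperbolic group that acts properly and cocompactly on a {\rm CAT(0)} cube complex. Fix any finite generating set of $G$ and any $M\lhd G$. For every $t\in[v(G/M),v(G)]$ there is $N\lhd G$ such that $N\subset M$ and $v(G/N)=t$. In particular, the growth rates of the quotients of $G$ fill the interval $[1,v(G)]$.
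\end{theorem}

By a theorem of Wise \cite{Wi} this applies to all finitely presented $C'(1/6)$ groups. The statement is false for general hyperbolic groups (Remark \ref{T}).

Call a family $\cN$ of normal subgroups of $G$ {\it uniformly subexponential} if
$$
\lim_{n\to\infty}\ \sup_{N\in\cN}\sqrt[n]{\#B_{G/N}(n)}=1 .
$$
We will see that the members of such a family can be intersected gradually, so that the growth rate of the quotient changes continuously. This reduces Theorem \ref{main} to the construction of families with a small intersection.

\begin{proposition}\label{free}
Let $k\ge2$ and $t<2k-1$. There is a uniformly subexponential family $\cN$ of normal subgroups of finite index in $F_k$ such that $F_k/\bigcap\cN$ is an amenable $2$-group of growth rate greater than $t$.
\end{proposition}

\begin{rem}
Our finite groups are finite versions of the permutational wreath products of Bartholdi and Erschler \cite{BE}, and the estimate from above is an adaptation of their bound on inverted orbits. Bounds on inverted orbits that are uniform in the base point appear in the work of Nekrashevych \cite{Ne}. Diagonal products of groups close to the Grigorchuk group were used by Kassabov and Pak \cite{KP1}, \cite{KP2}. Tamuz and Zheng \cite{TZ} used diagonal products to increase the entropy by a small amount. The new point here is to take the diagonal product over all positions of the lamp. This recovers almost all the growth of the free group, while each factor contributes nothing.
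\end{rem}

\section{Definitions and preliminary observations}

Let $M$ and $N$ be normal subgroups of $G$. We will use three elementary facts.
\begin{itemize}
\item[(a)] $v(G)\le\sqrt[n]{\#B_G(n)}$ for all $n\ge1$, since $\#B_G(n)$ is submultiplicative.
\item[(b)] $\#B_{G/N}(n)$ depends only on $N\cap B_G(2n)$.
\item[(c)] $v(G/M)\le v(G/(M\cap N))\le v(G/M)\,v(G/N)$, since $G/(M\cap N)$ maps onto $G/M$ and embeds diagonally in $G/M\times G/N$.
\end{itemize}
The intersection of the empty family of subgroups is understood to be $G$.

\begin{lemma}\label{cont}
Let $\cN$ be a uniformly subexponential family of normal subgroups of $G$ and let $M\lhd G$. There are subgroups $M_s\lhd G$, $s\in[0,1]$, non-increasing in $s$, such that
\begin{enumerate}
\item $M_0=M$, $M_1=M\cap\bigcap\cN$, and each $M_s$ is the intersection of $M$ with some members of $\cN$;
\item the function $s\mapsto v(G/M_s)$ is continuous.
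\end{enumerate}
\end{lemma}
{\bf Proof.}
Enumerate the elements of $G$ as $g_1,g_2,\dots$ and put
$$
\theta(N)=\frac12+\sum_{i:\,g_i\in N}3^{-i}\in[1/2,1],
\qquad
M_s=M\cap\bigcap_{N\in\cN,\ \theta(N)\le s}N .
$$
Only the continuity needs a proof. Given $\eps>0$, choose $n$ such that $\#B_{G/N}(n)\le(1+\eps)^n$ for all $N\in\cN$. If $g_i$ is the first element that lies in exactly one of $N$ and $N'$, then $|\theta(N)-\theta(N')|\ge3^{-i}/2$. Hence there is $\delta>0$ such that $|\theta(N)-\theta(N')|<\delta$ implies
$$
N\cap B_G(2n)=N'\cap B_G(2n).
$$

Let $s<s'<s+\delta$ and let $L$ be the intersection of those $N\in\cN$ for which $s<\theta(N)\le s'$. If there are no such $N$, then $G/L$ is trivial. Otherwise all these $N$, and therefore also $L$, have the same intersection with $B_G(2n)$. In both cases (a) and (b) give $v(G/L)\le1+\eps$. Since $M_{s'}=M_s\cap L$, we get from (c) that
$$
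v(G/M_s)\le v(G/M_{s'})\le(1+\eps)\,v(G/M_s).
$$
So $\log v(G/M_s)$ is uniformly continuous in $s$. \qed

\medskip
All actions below are right actions. Let $X_j=\{0,1\}^j$ and $X=\bigcup_{j\ge0}X_j$. The first Grigorchuk group $H=\langle a,b,c,d\rangle$ is a group of length-preserving permutations of $X$. The element $a$ changes the first digit of a string. An element $s\in\{b,c,d\}$ acts by $(iy)s=i(y\,s|_i)$, where $i\in\{0,1\}$, $y\in X$, and the {\it sections} $s|_i$ are
$$
b|_0=a,\quad b|_1=c,\qquad c|_0=a,\quad c|_1=d,\qquad d|_0=e,\quad d|_1=b.
$$
We use the following standard facts (\cite{Gri}, \cite[Chapter VIII]{Ha}). The four generators are involutions and $V=\{e,b,c,d\}$ is a subgroup, so $H=\langle a,b,c\rangle$. The group $H$ is transitive on each $X_j$. It is a $2$-group and $v(H)=1$; in particular it is amenable.

\begin{definition}
Let $A$ be a finite group and $x\in X_j$. The free product $A*H$ acts on $X_j\times A$ as follows. For $h\in H$ and $u\in A$
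$$
(y,\alpha)h=(yh,\alpha),\qquad
(y,\alpha)u=\begin{cases}(y,\alpha u)&\text{if }y=x,\\ (y,\alpha)&\text{if }y\ne x.\end{cases}
$$
Let $W_x$ be the resulting finite permutation group and $\rho_x:A*H\to W_x$ the corresponding epimorphism. Put
$$
\Gamma=(A*H)\Big/\bigcap_{x\in X}\ker\rho_x .
$$
We use the generating set $A\cup\{a,b,c,d\}$ for $A*H$.
\end{definition}

\begin{lemma}\label{struct}
The projection $A*H\to H$ factors through $\Gamma$, and the kernel of $\Gamma\to H$ embeds in a Cartesian power of $A$. The group $\Gamma$ is amenable. If $A$ is a $2$-group, then so is $\Gamma$.
\end{lemma}
{\bf Proof.}
An element of $A*H$ acts on first coordinates by its projection to $H$, and $H$ acts faithfully on $X$. So the projection factors through $\Gamma$. If the projection of $g$ is trivial, then $\rho_x(g)$ has the form $(y,\alpha)\mapsto(y,\alpha f_x(y))$, and $g\mapsto(f_x(y))_{x,y}$ gives the embedding. A Cartesian power of $A$ is locally finite and has the same exponent as $A$. This implies the last two statements. \qed

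\section{Estimate from below}

We first show that a word of length $2n$ in $\Gamma$ can store $n$ arbitrary elements of $A$.

\begin{lemma}\label{store}
For every $n$ there are $s_1,\dots,s_n\in\{a,b,c\}$ such that the $(\#A)^n$ products
$$
u_1s_1u_2s_2\cdots u_ns_n,\qquad u_i\in A,
$$
are pairwise distinct in $\Gamma$.
\end{lemma}
{\bf Proof.}
The Schreier graph of $X_j$ with respect to $a,b,c$ is connected, has $2^j$ vertices, and each vertex has at most three neighbours. So for large $j$ it contains pairwise distinct vertices $y_1,\dots,y_{n+1}$ with $y_{i+1}=y_is_i$, $s_i\in\{a,b,c\}$. The permutation $\rho_{y_i}(u_1s_1\cdots u_ns_n)$ sends $(y_1,e)$ to $(y_{n+1},u_i)$. Hence the image of the product in $\Gamma$ determines every $u_i$. \qed

\medskip
The elements to be stored will come from a subgroup of the following kind.

\begin{definition}
A subgroup $D$ of $G$ is {\it admissible} if it is residually finite and there are a subgroup $G_0\supset D$ of finite index in $G$ and an epimorphism $G_0\to D*F_3$ which is the identity on $D$. For any subgroup $D$ we put
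$$
v_G(D)=\limsup_{n\to\infty}\sqrt[n]{\#(D\cap B_G(n))}.
$$
\end{definition}

\begin{lemma}\label{adm}
Let $k\ge2$ and $t<2k-1$. Then $F_k$ has an admissible subgroup $D$ with $v_{F_k}(D)>t$. The corresponding subgroup $G_0$ can be taken normal, of index a power of $2$.
\end{lemma}
{\bf Proof.}
Let $z_1,\dots,z_k$ be the basis and let $\chi:F_k\to\Z$ be the exponent sum of $z_1$. Take $q\ge3$ and a power of two $m\ge2q+3$. By Schreier's theorem $G_0=\chi^{-1}(m\Z)$ is freely generated by
$$
z_1^m\quad\text{and}\quad z_1^iz_jz_1^{-i}\qquad(2\le j\le k,\ \ -q\le i<m-q).
$$
Let $D$ be generated by the elements $z_1^iz_jz_1^{-i}$ of this basis with $|i|\le q$. At least three elements of the basis remain, so $D$ is admissible. Note that $D$ contains every word $w$ such that $\chi(w)=0$ and $|\chi|\le q$ on all prefixes of $w$.

There are at least $(2k-1)^{q-3}$ reduced words of length $q$ that begin and end with $z_2$. Among them choose a set $Y$ on which $\chi$ is constant, with
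$$
\#Y\ge(2k-1)^{q-3}/(2q+1).
$$
Let $\bar w$ be obtained from $w$ by interchanging $z_1$ and $z_1^{-1}$. Then $w\bar w'\in D$ for $w,w'\in Y$. The words
$$
w_1\bar w_2w_3\bar w_4\cdots w_{2n-1}\bar w_{2n},\qquad w_i\in Y,
$$
are reduced, so they are $(\#Y)^{2n}$ distinct elements of $D$ of length $2nq$. Hence $v_{F_k}(D)\ge(\#Y)^{1/q}$, which is greater than $t$ for large $q$. \qed

\section{Estimate from above. Uniformly subexponential growth.}

\begin{notation}
Let $T=V\cup aV\subset H$. For $x\in X$ and a word $w$ in the letters $a,b,c,d$ put
$$
O_x(w)=\{xhq\mid h\in T,\ q\text{ is a suffix of }w\}.
$$
The empty word and $w$ itself count as suffixes. Let $\Delta(n)$ be the maximum of $\#O_x(w)$ over all $x\in X$ and all $w$ of length $|w|\le n$.
\end{notation}

Without the factor $h$ this would be the inverted orbit of \cite{BE}. The argument of \cite{BE} uses a base point fixed by $V$. The factor $h$ makes it work for all base points at once. The idea of weighting the letters is due to Bartholdi \cite{Ba}.

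\begin{lemma}\label{inv}
$\Delta(n)/n\to0$ as $n\to\infty$.
\end{lemma}
{\bf Proof.}
Give the letters $a,b,c,d$ the weights $3,5,4,3$ respectively, and let $\|w\|$ be the total weight of $w$. It suffices to find for each $j\ge0$ a constant $C_j\ge1$ such that for all $x$ and $w$
$$
\#O_x(w)\le3\,(7/8)^j\|w\|+C_j .
$$
We use induction on $j$.

{\bf Base.} We have $\#O_x(w)\le8(|w|+1)\le3\|w\|+8$.

{\bf Induction step.} If $x$ is empty, then $\#O_x(w)=1$. Otherwise let $x'$ be $x$ without its first digit.

Since $TV=T$, the set $O_x(w)$ does not change if we use only the empty suffix and the suffixes beginning with $a$. So it does not change if each maximal subword in $b,c,d$ is replaced by its value in $V$, written as one letter or as the empty word. This does not increase the weight. Hence we can assume that each occurrence of $b$, $c$ or $d$ is preceded by $a$, unless it is the first letter.

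Let $w=s_1\cdots s_n$. For $\delta\in\{0,1\}$ define a word $w_\delta$ as follows. Erase the letters $a$ of $w$. Replace each $s_l\in\{b,c,d\}$ by $s_l|_i$, where $i$ is the digit such that $i\,s_{l+1}\cdots s_n=\delta$, and omit trivial sections. If $q$ is a suffix of $w$ and $iq=\delta$, then there is a suffix $q'$ of $w_\delta$ such that $(iy)q=\delta(yq')$ for all $y\in X$. Also, for $h\in T$ we have $xh=i(x'h')$ for some digit $i$ and some $h'\in V\cup\{a\}\subset T$. Therefore
$$
O_x(w)\subset 0\,O_{x'}(w_0)\ \cup\ 1\,O_{x'}(w_1).
$$
An occurrence of $b$, $c$, $d$ in $w$ contributes $7$, $6$, $5$ respectively to $\|w_0\|+\|w_1\|$, while $ab$, $ac$, $ad$ have weights $8$, $7$, $6$. Hence
$$
\|w_0\|+\|w_1\|\le\tfrac78\,(\|w\|+3).
$$
The induction hypothesis, applied to $w_0$ and $w_1$, gives the inequality for $j+1$ with $C_{j+1}=2C_j+9$. \qed

\begin{lemma}\label{unif}
For every finite group $A$ the family $\{\ker\rho_x\mid x\in X\}$ is uniformly subexponential.
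\end{lemma}
{\bf Proof.}
Fix $x$. Take a word of length at most $n$ in the generators of $A*H$, and let $w$ be the word obtained by erasing the letters from $A$. The original word acts by
$$
(y,\alpha)\mapsto(yw,\alpha f(yw))
$$
for some function $f$ with values in $A$. The second coordinate can change only at a moment when the first coordinate is $x$. Hence $f$ is trivial outside the set
$$
I=\{xq\mid q\text{ is a suffix of }w\}\subset O_x(w).
$$
So the element of $W_x$ is determined by the value of $w$ in $H$, the set $I$ and the restriction of $f$ to $I$.

Put $r=\Delta(n)+1$. Choose one suffix $q$ for each point of $I$ and cut $w$ where these suffixes begin. Adding empty factors if necessary, we get $w=p_1p_2\cdots p_r$ with
$$
I=\{xp_ip_{i+1}\cdots p_r\mid1\le i\le r\}.
$$
Thus the values of $p_1,\dots,p_r$ in $H$ determine both $I$ and the value of $w$. There are at most $\binom{n+r}{r}$ possibilities for the lengths of $p_1,\dots,p_r$. Given $\eps>0$, choose $C$ such that $\#B_H(l)\le C(1+\eps)^l$ for all $l\ge0$. Then
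$$
\#B_{W_x}(n)\le\binom{n+r}{r}\,C^r(1+\eps)^n(\#A)^r .
$$
The right side does not depend on $x$. By Lemma \ref{inv} we have $r=o(n)$, so its $n$-th root tends to $1+\eps$. \qed

\section{Proof of Proposition \ref{free} and of Theorem \ref{main}}

The two estimates combine into a statement about an arbitrary finitely generated group.

\begin{proposition}\label{gen}
Let $D$ be an admissible subgroup of $G$ and let $t<v_G(D)$. There is a uniformly subexponential family $\cN$ of normal subgroups of finite index in $G$ such that $v(G/\bigcap\cN)>t$.
\end{proposition}
{\bf Proof.}
Choose $\hat a,\hat b,\hat c\in G_0$ that are mapped to a basis of $F_3$, and let $l_0$ be the maximum of their lengths in $G$. Since $t<v_G(D)$, there is $l$ such that the set $U=D\cap B_G(l)$ satisfies
$$
(\#U)^{1/(l+l_0)}>t .
$$
Choose a finite quotient $A$ of $D$ into which $U$ injects. Let $\psi$ be the composition
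$$
G_0\to D*F_3\to A*H
$$
which is the quotient map on $D$ and sends $\hat a,\hat b,\hat c$ to $a,b,c$.

We induce $\psi$ to $G$ in the usual way. Let $R\ni e$ be a set of representatives of the right cosets of $G_0$. For $r\in R$ and $g\in G$ write $rg=\kappa(r,g)\,r^g$ with $\kappa(r,g)\in G_0$ and $r^g\in R$. Let $P$ be the finite group formed by the permutations $r\mapsto r^g$. Since $\kappa(r,gg')=\kappa(r,g)\kappa(r^g,g')$, the formula
$$
\Psi(g)=\Big(\big(\psi(\kappa(r,g))\big)_{r\in R},\ r\mapsto r^g\Big)
$$
defines a homomorphism $\Psi:G\to(A*H)^R\rtimes P$. Applying $\rho_x$ in each coordinate we get a homomorphism from $G$ to the finite group $W_x^R\rtimes P$. Let $K_x$ be its kernel and let $\cN=\{K_x\mid x\in X\}$. Then $\Psi$ induces an embedding
\begin{equation}\label{emb}
G\big/{\textstyle\bigcap}\cN\ \hookrightarrow\ \Gamma^R\rtimes P .
\end{equation}

There is an integer $C$ such that for all $n$ and all $g\in B_G(n)$ the coordinates of $\Psi(g)$ have length at most $Cn$. Hence
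$$
\#B_{G/K_x}(n)\le\#P\cdot\big(\#B_{W_x}(Cn)\big)^{\#R},
$$
and $\cN$ is uniformly subexponential by Lemma \ref{unif}.

Now take $s_1,\dots,s_n$ from Lemma \ref{store} and consider the products
$$
u_1\hat s_1u_2\hat s_2\cdots u_n\hat s_n,\qquad u_i\in U.
$$
They lie in $G_0\cap B_G(n(l+l_0))$. For $g\in G_0$ the coordinate of $\Psi(g)$ at $e\in R$ is $\psi(g)$. So by Lemma \ref{store} these $(\#U)^n$ products have distinct images in $\Gamma^R\rtimes P$. Therefore
$$
v\big(G\big/{\textstyle\bigcap}\cN\big)\ge(\#U)^{1/(l+l_0)}>t .
$$
\qed

\medskip
{\bf Proof of Proposition \ref{free}.}
Apply the preceding construction to the subgroups $D$ and $G_0$ of Lemma \ref{adm}. Then $P\cong F_k/G_0$ is a finite $2$-group. A free group is residually a finite $p$-group for every prime $p$, so we can take $A$ to be a $2$-group. By (\ref{emb}) and Lemma \ref{struct}, $F_k/\bigcap\cN$ is an amenable $2$-group. \qed

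\medskip
{\bf Proof of Theorem \ref{main}.}
The value $2k-1$ is attained by $F_k$, so it suffices to prove statements 1 and 2.

{\bf Proof of 1.}
For $i\ge1$ let $\cN_i$ be given by Proposition \ref{free} for the number $2k-1-1/i$. Start with $M_0=F_k$. When $M_{i-1}$ is defined, apply Lemma \ref{cont} to $\cN_i$ and $M_{i-1}$, and shift the parameter to define $M_s$ for $s\in[i-1,i]$. The function $v(F_k/M_s)$ is continuous and non-decreasing on $[0,\infty)$. It equals $1$ at $s=0$, and it tends to $2k-1$ because $M_i\subset\bigcap\cN_i$. For $1\le t<2k-1$ put $N_t=M_s$, where $s$ is the least number with $v(F_k/M_s)=t$.

The subgroups $N_t$ decrease. Each of them is an intersection of normal subgroups of finite index, so $F_k/N_t$ is residually finite. For some $n$ the group $F_k/N_t$ is a quotient of $F_k/M_n$, which embeds in $\prod_{i\le n}(F_k/\bigcap\cN_i)$. Hence it is an amenable $2$-group.

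{\bf Proof of 2.}
Let $\cN$ be given by Proposition \ref{free} for the number $t$. Repeat its construction, taking for $A$ a $3$-group. This gives a second uniformly subexponential family $\cN'$ with $v(F_k/\bigcap\cN')>t$. For this second construction let $M\supset\bigcap\cN'$ be the kernel of
$$
F_k\to\Gamma^R\rtimes P\to H^R\rtimes P.
$$
Then $v(F_k/M)=1$, and $M/\bigcap\cN'$ is a $3$-group by Lemma \ref{struct}.

Lemma \ref{cont}, applied to $\cN'$ and $M$, gives a decreasing chain of normal subgroups $L_\tau$, $\tau\in[1,t]$, such that $\bigcap\cN'\subset L_\tau\subset M$ and $v(F_k/L_\tau)=\tau$. The same lemma, applied to $\cN$ and $L_\tau$, gives a normal subgroup $L'_\tau$ such that
$$
L_\tau\cap{\textstyle\bigcap}\cN\subset L'_\tau\subset L_\tau,\qquad v(F_k/L'_\tau)=t .
$$
Let $\tau<\sigma$ and take $g\in L_\tau\setminus L_\sigma$. Some power $g^{2^i}$ lies in $\bigcap\cN$, and hence in $L'_\tau$. It does not lie in $L_\sigma$, because $M/L_\sigma$ is a $3$-group. So the subgroups $L'_\tau$ are pairwise distinct. A countable group admits only countably many epimorphisms from $F_k$. Hence the groups $F_k/L'_\tau$ fall into $2^{\aleph_0}$ isomorphism classes. \qed

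\begin{corollary}
For $k\ge2$ the growth rates of finitely presented $k$-generated groups are dense in $[1,2k-1]$.
\end{corollary}
{\bf Proof.}
We argue as in Lemma 1 of \cite{Er}. Given $t\in[1,2k-1]$, take $N$ with $v(F_k/N)=t$. Let $Q_n$ be the group whose relators are the elements of $N\cap B_{F_k}(2n)$. It maps onto $F_k/N$, so by (a) and (b)
$$
t\le v(Q_n)\le\sqrt[n]{\#B_{F_k/N}(n)} .
$$
Hence $v(Q_n)\to t$. \qed

\section{Proof of Theorem \ref{hyp}}

If $G$ is elementary, then $v(G)=1$ and there is nothing to prove. So assume that $G$ is non-elementary. We need an analogue of Lemma \ref{adm}, and for this we use four known results.

\begin{itemize}
\item[(i)] (Agol \cite{Ag}.) Some subgroup $G_1$ of finite index in $G$ is the fundamental group of a compact non-positively curved special cube complex $Z$. Special means that the hyperplanes are embedded and two-sided, no hyperplane directly self-osculates, and no two hyperplanes inter-osculate. In particular $G_1$ is torsion-free.
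\item[(ii)] (Haglund and Wise \cite[Sections 6 and 7]{HW}.) Such a hyperbolic group $G_1$ is residually finite, and each of its quasiconvex subgroups is a retract of a subgroup of finite index.
\item[(iii)] (Arzhantseva \cite{Ar}.) Let $D$ be a quasiconvex subgroup of infinite index in a non-elementary torsion-free hyperbolic group. Then there is $g\ne e$ such that $\langle D,g\rangle$ is quasiconvex and is the free product $D*\langle g\rangle$.
\item[(iv)] (Rapid decay; Jolissaint, de la Harpe \cite{Ha2}.) There is a polynomial $p$ such that $\|f*f'\|_2\le p(l)\|f\|_2\|f'\|_2$ for all $f,f'\in\ell^2(G)$ with $f$ supported in $B_G(l)$.
\end{itemize}

Quasiconvex subgroups of infinite index and almost maximal growth were constructed in special groups by Li and Wise \cite{LW}. We need such subgroups for an arbitrary word metric on $G$, so we include a proof.

\begin{lemma}\label{chi}
There is an epimorphism $\chi:G_1\to\Z$ such that every finite subset of $\ker\chi$ lies in a subgroup of $\ker\chi$ which is quasiconvex in $G_1$.
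\end{lemma}
{\bf Proof.}
We first recall why some hyperplane does not separate $Z$. Suppose that all of them do. Then a closed edge path crosses each hyperplane an even number of times. Consider the shortest closed edge paths that are not null-homotopic, and their subpaths $f_0f_1\cdots f_{r+1}$ in which the edges $f_0$ and $f_{r+1}$ cross the same hyperplane $\Pi$. Choose the path and the subpath so that $r\ge0$ is minimal. Then $f_0,\dots,f_r$ cross pairwise distinct hyperplanes.

Suppose that $r>0$. The subpath crosses the hyperplane $\Pi_1$ of $f_1$ exactly once. So $\Pi_1$ separates the midpoints of $f_0$ and $f_{r+1}$, and hence meets $\Pi$. Since there is no inter-osculation, $f_0$ and $f_1$ are consecutive sides of a square. Replacing them by the other two sides decreases $r$, a contradiction.

Suppose that $r=0$. The edges $f_0^{-1}$ and $f_1$ start at the same vertex, so they cross the separating hyperplane $\Pi$ in the same direction. Since there is no direct self-osculation, $f_1=f_0^{-1}$. Then the path can be shortened, again a contradiction.

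Now let $\Pi$ be a non-separating hyperplane and let $\chi$ be the algebraic intersection number with $\Pi$. It is onto. The cover of $Z$ corresponding to $\ker\chi$ is a bi-infinite chain of copies of $Z\setminus\Pi$, separated by lifts $\Pi^{(n)}$, $n\in\Z$, of $\Pi$. Remove the open cubes that meet $\Pi^{(-n)}$ or $\Pi^{(n)}$, and let $Z_n$ be the component between these two hyperplanes. It is a compact subcomplex. Its vertex links are full subcomplexes of the links in the cover, so it is locally convex. Therefore $\pi_1(Z_n)$ embeds in $G_1$ and acts cocompactly on a convex subcomplex of the universal cover, and so it is quasiconvex. These subgroups increase and exhaust $\ker\chi$. \qed

\begin{lemma}\label{admhyp}
For $1\le t<v(G)$ the group $G$ has an admissible subgroup $D$ with $v_G(D)>t$.
\end{lemma}
{\bf Proof.}
Fix representatives of the right cosets of $G_1$, and write each $g\in B_G(l)$ as $g_1r$, where $g_1\in G_1$ and $r$ is a representative. The pair $(\chi(g_1),r)$ takes at most $Cl$ values, where $C$ does not depend on $l\ge1$. By (a) this pair is constant on a set $Y\subset B_G(l)$ with
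$$
\#Y\ge v(G)^l/(Cl).
$$
Then $YY^{-1}\subset\ker\chi$. By Lemma \ref{chi} there is a quasiconvex subgroup $D$ with $YY^{-1}\subset D\subset\ker\chi$. It has infinite index in $G_1$.

Let $f$ be the $n$-th convolution power of $1_Y*1_{Y^{-1}}$. It is supported in $D\cap B_G(2nl)$ and $\|f\|_1=(\#Y)^{2n}$. By (iv) we have $\|f\|_2\le p(l)^{2n}(\#Y)^n$. The Cauchy--Schwarz inequality gives
$$
\#(D\cap B_G(2nl))\ge\|f\|_1^2/\|f\|_2^2\ge\big(\#Y/p(l)^2\big)^{2n}.
$$
Hence
$$
v_G(D)\ge v(G)\,\big(Cl\,p(l)^2\big)^{-1/l}.
$$
Fix $l$ so that the right side is greater than $t$. In particular $D$ is non-trivial.

Take $g\in G_1$ as in (iii). The subgroup $D*\langle g^2\rangle$ is a proper free factor of $D*gDg^{-1}*\langle g^2\rangle$, which has index $2$ in $D*\langle g\rangle$. So it is undistorted, hence quasiconvex, and it has infinite index. Repeating this step two more times we get a quasiconvex subgroup $D*F_3$ of $G_1$. By (ii) it is a retract of a subgroup of finite index, and $D$ is residually finite. So $D$ is admissible. \qed

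\medskip
{\bf Proof of the theorem.}
For $t=v(G)$ take $N=\{e\}$. Let $v(G/M)\le t<v(G)$. Lemma \ref{admhyp} and Proposition \ref{gen} give a uniformly subexponential family $\cN$ with $v(G/\bigcap\cN)>t$. The subgroups $M_s\subset M$ of Lemma \ref{cont} satisfy $v(G/M_0)\le t<v(G/M_1)$. Hence $v(G/M_s)=t$ for some $s$. \qed

\begin{rem}\label{T}
The conclusion of Theorem \ref{hyp} fails for infinite hyperbolic groups with property (T), by a well-known argument. Let $\kappa>0$ be a Kazhdan constant of the generating set and let $Q$ be an infinite quotient. Then $\ell^2(Q)$ has no non-zero invariant vectors. Looking at the indicator function of $B_Q(n)$ we get $\#B_Q(n+1)\ge(1+\kappa^2/2)\,\#B_Q(n)$. So no quotient has growth rate in $(1,1+\kappa^2/2)$.
\end{rem}

\begin{rem}
Our results concern groups with a given generating set. We do not determine which numbers occur as the infimum of $v(G)$ over all generating sets of $G$, nor exactly which numbers are growth rates of finitely presented groups.
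\end{rem}

\end{document}
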